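# Boundary regularity for the Lagrangian mean curvature equation with Hölder continuous phase

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Schauder regularity at the boundary for viscosity solutions of the Lagrangian mean curvature equation, with no restriction on the size of the phase. The domain is uniformly convex, the boundary data are $C^3$, and the phase has a $C^1$ trace. A $C^\alpha$ phase with $\alpha>1/2$ then gives $C^{2,\alpha}$ regularity near each boundary point where the phase avoids $n-1$ special values. A Lipschitz phase gives it near every boundary point. The exponent $1/2$ is optimal in all dimensions, and the Lipschitz condition is optimal on the Hölder scale in the plane.

## 1. Introduction

Caffarelli, Nirenberg and Spruck [4] began the study of the Dirichlet problem
$$\Theta(D^2u):=\sum_{i=1}^n\arctan\lambda_i(D^2u)=\psi\ \ \text{in }\Omega,\qquad u=\varphi\ \ \text{on }\partial\Omega, \tag{1.1}$$
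where $\Omega\subset\mathbb R^n$ is bounded and $n\ge2$. The function $\psi:\overline\Omega\to(-n\pi/2,n\pi/2)$ is the phase of the Lagrangian graph of $Du$, and it determines the mean curvature of that graph. We call the numbers $(n-2k)\pi/2$, $k=1,\dots,n-1$, *special values*.

When $|\psi|\ge(n-2)\pi/2$ the level sets of $\Theta$ are convex. In that range second derivative estimates at the boundary were proved in [4, 6, 1, 14], for phases at least $C^{1,1}$ and $C^4$ data. Interior estimates hold there for Lipschitz phases [8], but not for Hölder phases [23]. In the remaining, subcritical, range the convexity is lost, and solutions can have interior singularities [16, 21, 15]. Continuous viscosity solutions exist for constant phases [10] and for phases that avoid the special values [5]. For general continuous phases they need not be unique [3].

For the Monge–Ampère equation, Trudinger and Wang [20] proved $C^{2,\alpha}$ regularity up to the boundary with a Hölder continuous right hand side. Our first theorem is the corresponding boundary result for (1.1).

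**Theorem 1.1.** *Let $\Omega$ be uniformly convex with $\partial\Omega\in C^3$, and let $\varphi\in C^3(\overline\Omega)$. Suppose $\psi\in C^\alpha(\overline\Omega)$ with $\frac12<\alpha<1$, and $\psi|_{\partial\Omega}\in C^1$. Let $u\in C^0(\overline\Omega)$ be a viscosity solution of (1.1). If $x_0\in\partial\Omega$ and $\psi(x_0)$ is not a special value, then $u\in C^{2,\alpha}(\overline\Omega\cap B_r(x_0))$ for some $r>0$.*

The phase may be subcritical and may cross special values elsewhere, so no comparison principle is assumed. At the special values we need more.

**Theorem 1.2.** *If in addition $\psi$ is Lipschitz in $\overline\Omega$, then the conclusion holds at every $x_0\in\partial\Omega$ and for every $\alpha<1$. In particular the singular set of $u$ is a compact subset of $\Omega$.*

The two thresholds cannot be lowered.

**Theorem 1.3.** *Let $\Omega$ be the unit ball and $\varphi=0$.*

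*(i) For every $n\ge2$ and every non-special value $c$, there is $\psi\in C^{1/2}(\overline\Omega)$ with $\psi=c$ on $\partial\Omega$ such that (1.1) has a solution whose Hessian is unbounded near each boundary point.*

*(ii) For $n=2$ and every $\alpha\in(\frac12,1)$, there is $\psi\in C^\alpha(\overline\Omega)$ with $C^1$ trace such that (1.1) has a solution whose Hessian is unbounded near a boundary point where $\psi=0$.*

For $n=2$ and $\psi=\pi/2$, equation (1.1) is the Monge–Ampère equation. Hence $C^3$ cannot be weakened to $C^{2,1}$ in the hypotheses on $\partial\Omega$ and $\varphi$ [22]. We do not know whether (ii) holds for $n\ge3$, and we give no quantitative lower bound for $r$.

The starting point is the main device of [20]. There the trace of the right hand side is mollified at a scale tied to the thickness of a boundary layer and extended along normals, and comparisons are made in shrinking layers. We apply this to the normal slope at which the double normal derivative would become infinite. That such a slope should be avoided strictly is familiar from [4, 19].

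We then follow the order of [20]: a rough bound for the mixed derivatives, a sharp bound, their continuity, and a perturbation argument. The tools used there depend on concavity. We replace them by the two-point method of Ishii and Lions [11] and two matrix inequalities for $\Theta$, the second of which is in the spirit of the weak Bernstein method of Barles [2]. A two-point method was recently used for interior gradient bounds for the three dimensional equation with constant phase [13].

Section 2 contains the matrix inequalities, and Section 3 the boundary layer argument. The mixed derivatives are bounded in Sections 4 and 5. Section 6 proves their continuity by a two-point version of Krylov's oscillation argument [12]. Theorems 1.1 and 1.2 are proved in Section 7, and Theorem 1.3 in Section 8.

## 2. Preliminary estimates

We often use the symmetry $(u,\varphi,\psi)\to(-u,-\varphi,-\psi)$. For a symmetric matrix $M$ write $M[\xi]=M\xi\cdot\xi$ and $A_M=(I+M^2)^{-1}$. For a unit vector $\nu$, let $\Theta_\nu(M)$ be the phase of the restriction of the form $M$ to $\nu^\perp$.

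The derivative of $\Theta$ at $M$ is $A_M$, and $|A_M|,|MA_M|\le1$. Hence, with $C$ independent of $M$,
$$|\Theta(J^TMJ+B)-\Theta(M)|\le C(|J-I|+|B|)\quad\text{if }|J-I|\le\tfrac12. \tag{2.1}$$
Since $\Theta(M)$ is a continuous argument of $\det(I+iM)$, taking a Schur complement gives
$$\Theta(M)-\Theta_\nu(M)=\arg(1+iM[\nu]+w),\qquad \operatorname{Re}w\ge0,\quad |w|\le|M\nu-M[\nu]\nu|^2. \tag{2.2}$$
For $s\ge0$ we also have
$$X\le M-s\,p\otimes p,\quad Y\ge M+s\,p\otimes p\quad\Longrightarrow\quad\Theta(Y)-\Theta(X)\ge\arctan(sA_M[p]). \tag{2.3}$$
Indeed, the numbers $|\Theta(M\pm s\,p\otimes p)-\Theta(M)|$ are the arguments in $[0,\pi)$ of $1\pm s(MA_M)[p]+isA_M[p]$, and one of these has real part at most $1$.

Given symmetric matrices $X,Y,P$, set
$$\mathcal D_P(\eta,\zeta)=(X-P)[\eta+\zeta]-(Y-P)[\eta]=X[\eta+\zeta]-Y[\eta]-2P\zeta\cdot(\eta+\tfrac12\zeta).$$

**Lemma 2.1.** *Let $|e|=1$ and $L\ge0$. Suppose $\mathcal D_P(\eta,\tau e)\le-L\tau^2$ for all $\eta\in\mathbb R^n$, $\tau\in\mathbb R$. Then there is $M$ with $X\le M\le Y$ and $Me=Pe$, and*
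$$\Theta(Y)-\Theta(X)\ge\arctan\frac{L}{1+|Pe|^2}.$$

*Proof.* Let $\lambda=(Y-P)[e]$. The choice $\eta=-\tau e$ shows $\lambda\ge L$. If $\lambda=0$, then $(Y-P)[\xi-\tau e]$ is affine in $\tau$ and bounded below. So $(Y-P)e=0$, and we take $M=Y$.

Otherwise put $p=(Y-P)e/\lambda$ and $M=Y-\lambda\,p\otimes p$. Then $p\cdot e=1$, $Me=Pe$ and $Y\ge M+L\,p\otimes p$. Given $\xi$, take $\tau=p\cdot\xi$ and $\eta=\xi-\tau e$. Then $p\cdot\eta=0$, so $(Y-P)[\eta]=(M-P)[\xi]$. Thus $X\le M-L\,p\otimes p$. Finally $1=(p\cdot e)^2\le A_M[p](1+|Me|^2)$, and (2.3) applies. $\square$

**Lemma 2.2.** *Let $|\nu|=1$, $N>0$, $L\ge0$, $K\ge1$. Suppose $|P|\le K$, the restriction of $P$ to $\nu^\perp$ is bounded by $C_0$, and both $\Theta(X)$ and $\Theta(Y)$ lie within $\frac\pi2-\sigma$ of $\Theta_\nu(P)$, where $\sigma>0$. If*
$$\mathcal D_P(\eta,\zeta)\le N|\zeta|^2-L(\nu\cdot\eta)^2\qquad\text{for all }\eta\in\mathbb R^n,\ \zeta\perp\nu,$$
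*then $\Theta(Y)-\Theta(X)\ge c\min\{1/N,L/K^2\}$, with $c=c(n,C_0,\sigma)>0$.*

*Proof.* Let $\Pi$ be the projection on $\nu^\perp$, let $\tau_1,\dots,\tau_{n-1}$ be an orthonormal basis of $\nu^\perp$, and put $B=\Pi P\Pi$. We claim that $|\Theta(M)-\Theta_\nu(P)|\le\frac\pi2-\sigma$ implies
$$A_M[\nu]+\sum_iA_M[(M-B)\tau_i]\ge c. \tag{2.4}$$
If $M$ has orthonormal eigenvectors $\xi_j$ and eigenvalues $\tan\vartheta_j$, the left hand side equals
$$\sum_j\Big(\cos^2\vartheta_j\,(\xi_j\cdot\nu)^2+|\sin\vartheta_j\,\Pi\xi_j-\cos\vartheta_j\,B\xi_j|^2\Big).$$
Suppose this tends to zero along a sequence, and pass to the limit in $B,\xi_j,\vartheta_j$. For each $j$, either $\cos\vartheta_j=0$ and $\xi_j=\pm\nu$, or $\xi_j\perp\nu$ and $B\xi_j=\tan\vartheta_j\,\xi_j$. Exactly one $j$ is of the first kind. Hence $\sum\vartheta_j=\Theta_\nu(B)\pm\frac\pi2$, a contradiction.

Since $(P-B)\tau_i$ is parallel to $\nu$, (2.4) gives
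$$K^2A_M[\nu]+\sum_iA_M[(M-P)\tau_i]\ge c. \tag{2.5}$$
For $0<s<1$ define $M_s$ by
$$(M_s-P)[\xi]=\min_{\zeta\perp\nu}\Big\{(Y-P)[\xi-\zeta]+\frac Ns|\zeta|^2\Big\}-sL(\nu\cdot\xi)^2.$$
The hypothesis with $\eta=-\zeta$ shows that the expression in braces is strictly convex in $\zeta$. It also gives $X\le M_s\le Y$, so (2.5) holds for $M_s$. The minimizer satisfies $N\zeta/s=\Pi(M_s-P)\xi$. Therefore
$$-\frac{d}{ds}\Theta(M_s)=\frac1N\sum_iA_{M_s}[(M_s-P)\tau_i]+LA_{M_s}[\nu]\ge c\min\{1/N,L/K^2\}.$$
Integrate in $s$. $\square$

For a pair of points $x,y$ we always write $m=(x+y)/2$ and $z=y-x$.

**Lemma 2.3.** *Let $w$ be a continuous viscosity solution of $F(x,Dw,D^2w)=f$, with $f$ continuous and $F$ Lipschitz on the set of admissible gradients of $w$. Let $\mathcal S$ be a linear subspace and $\Phi(m,z)$ a $C^2$ function. Suppose $w(y)-w(x)-\Phi$, restricted to $z\in\mathcal S$, has a local maximum at an interior pair $x,y$. Then for each $\delta>0$ there are $p,q,X,Y$ with $q-p=D_m\Phi$,*
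$$F(y,q,X)\ge f(y)-\delta,\qquad F(x,p,Y)\le f(x)+\delta,$$
$$X[\eta+\zeta]-Y[\eta]\le D^2\Phi[(\eta+\tfrac12\zeta,\zeta)]\qquad\text{for }\eta\in\mathbb R^n,\ \zeta\in\mathcal S.$$
*Moreover $p$ is a limit of subgradients of $w$ at points within $\delta$ of $x$.*

*Proof.* Make the maximum strict by a quartic term, and replace the constraint by the penalty $k\operatorname{dist}(z,\mathcal S)^2$. As $k\to\infty$ the maximum points converge to $(x,y)$. The theorem on sums [7, Theorem 3.2] gives a limiting superjet $(q,X)$ and subjet $(p,Y)$, with $\operatorname{diag}(X,-Y)$ bounded above by the Hessian of the test function plus an arbitrarily small error. The penalty contributes neither to $q-p$ nor to variations with $\zeta\in\mathcal S$. The remaining errors are removed by small changes in $q,X,Y$, using the Lipschitz continuity of $F$. $\square$

In each application we let $\delta\to0$ at the end, and we omit $\delta$ from the formulas. From now on $u$ is as in Theorem 1.1, and $d$ is the distance to $\partial\Omega$.

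**Lemma 2.4.** *We have $|u-\varphi|\le C_0d$, and $u$ is Lipschitz in $\overline\Omega$.*

*Proof.* Adding a large multiple of a uniformly convex defining function to $\varphi$ gives a strict subsolution, and subtracting it gives a strict supersolution. This proves the first claim.

Fix a unit vector $e$, and suppose
$$u(x+se)-u(x)-Ks(2-s^{1/2}),\qquad 0\le s\le1,$$
has a positive maximum. Then $Ks\le2\sup|u|$. For large $K$, the first claim shows that both points are interior. Lemmas 2.3 and 2.1, with $\mathcal S=\mathbb Re$, $P=0$ and $L=\frac34Ks^{-1/2}$, give $\pi/4\le Cs^\alpha$. This is false for large $K$. $\square$

## 3. Nondegeneracy at the boundary

Let $D_t=\{x\in\Omega: d(x)<t\}$, with $t$ small, and let $\hat x$ be the boundary point nearest to $x$. Define
$$H(x,\lambda)=\Theta_{Dd(x)}\big(D^2\varphi(x)+\lambda D^2d(x)\big).$$
This is the tangential phase of a function whose normal slope exceeds that of $\varphi$ by $\lambda$. The function $H$ is $C^1$. By uniform convexity $H_\lambda<0$, and $H$ decreases from $(n-1)\pi/2$ to $-(n-1)\pi/2$.

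**Lemma 3.1.** *There are $\sigma,t_1>0$ such that*
$$\big|H\big(\hat x,(u-\varphi)(x)/d(x)\big)-\psi(\hat x)\big|\le\frac\pi2-2\sigma\qquad\text{in }D_{t_1}.$$

*Proof.* Define $\beta\in C^1(\partial\Omega)$ by $H(x,\beta(x))=\Gamma(\psi(x))-\frac\pi2$. Here $\Gamma$ is a smooth function with $\Gamma(s)\ge s$ and $\Gamma>-(n-2)\pi/2$. We choose it so that $\Gamma(s)=s$ except where $\Gamma(s)$ is so close to $-(n-2)\pi/2$ that $\beta\ge C_0+2$. Extend $\beta$ to both sides of $\partial\Omega$, constant along normals. By symmetry it suffices to bound $(u-\varphi)/d-\beta$ by a negative constant near $\partial\Omega$.

Let $\beta_t$ be the mollification of $\beta$ at scale $\sqrt t$, by an even kernel. Since $\beta\in C^1$ and $\alpha>\frac12$, we have in $D_t$
$$|D\beta_t|\le C,\qquad|\beta_t-\beta|+t|D^2\beta_t|+t^\alpha\le\epsilon(t)\sqrt t,\qquad\epsilon(t)\to0\ \text{ as }t\to0.$$
For $|\mu|\le\frac12$ and $N\ge0$ consider
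$$\bar u=\varphi+d(\beta_t+\mu)+Nd^2.$$
Suppose $u-\bar u$ has a positive maximum over $\overline D_t$ at an interior point $x$. Then $\beta(x)<C_0+2$, so $\Gamma(\psi(\hat x))=\psi(\hat x)$.

The tangential part of $D^2\bar u$ is that of $D^2\varphi+(\beta_t+\mu+2Nd)D^2d+dD^2\beta_t$. Its mixed part is bounded, and its normal entry is at most $2N+C$. Using $\Theta(D^2\bar u)\ge\psi(x)$, (2.2), $H_\lambda<0$ and $|\psi(x)-\psi(\hat x)|\le Ct^\alpha$, we obtain
$$0\le H(\hat x,\beta+\mu)-H(\hat x,\beta)+C\epsilon(t)\sqrt t-\frac{c}{1+N}. \tag{3.1}$$
Thus $u\le\bar u$ in $D_t$ whenever (3.1) fails and $u\le\bar u$ on $\{d=t\}$.

Let $S(t)=\sup_{D_t}((u-\varphi)/d-\beta)_+$. First take $\mu=C_1\epsilon(t)\sqrt t$ with $C_1$ large, and $N=S(t)/t$. Both conditions hold for small $t$, and we get
$$S(t/4)\le C\epsilon(t)\sqrt t+\tfrac14S(t).$$
By iteration, $S(t)=o(\sqrt t)$.

Next take $\mu=-\kappa\sqrt t$ and $N=3\kappa/\sqrt t$. Fix $\kappa$ small, and then $t$ so small that $\sqrt t\le\kappa$, $\epsilon(t)\le\kappa/4$ and $S(t)\le\kappa\sqrt t$. The right hand side of (3.1) is at most $(C\kappa-c/(4\kappa))\sqrt t<0$, and $u\le\bar u$ on $\{d=t\}$. Hence $(u-\varphi)/d\le\beta-\kappa\sqrt t/2$ in $D_{t/12}$. $\square$

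## 4. Mixed derivative estimates at the boundary

Let $x_0=0$ and $\Omega\subset\{x_n>0\}$, with $\partial\Omega$ given locally by $x_n=\rho(x')$. In a small half ball put
$$v(x)=(u-\varphi)(x',x_n+\rho(x')),\qquad f(x)=\psi(x',x_n+\rho(x')).$$
Then $v$ is Lipschitz, vanishes on $\{x_n=0\}$, and solves
$$F(x,v_n,D^2v):=\Theta\big(J^TD^2v\,J+B(x,v_n)\big)=f. \tag{4.1}$$
Here $J\xi=\xi-(D\rho\cdot\xi')e_n$ and $B(x,\lambda)=D^2\varphi-\lambda D^2\rho$. By (2.1), $F$ is Lipschitz for bounded $v_n$, uniformly in the matrix variable.

Set $\nu=J^Te_n/|J^Te_n|$ and $I'=I-e_n\otimes e_n$, so that $J^TI'J=I'$. Write $H(\lambda)=H(0,\lambda)=\Theta_{e_n}(B(0,\lambda))$. By Lemma 3.1,
$$|H(v(x)/x_n)-f(0)|\le\frac\pi2-\sigma\qquad\text{near }0. \tag{4.2}$$

A pair $x,y$ is *horizontal* if $x_n=y_n$. We then write $t=x_n$, $h=|z|$ and $e=z/h$. Let $\Phi=t\,a\cdot z+\Psi(m,h)$, with $a\in\mathbb R^{n-1}$. For $\zeta_n=0$, $\tau=\zeta\cdot e$ and $\xi=\eta+\frac12\zeta$,
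$$D^2\Phi[(\xi,\zeta)]=\Psi_{hh}\tau^2+\frac{\Psi_h}h(|\zeta|^2-\tau^2)+2\tau D_m\Psi_h\cdot\xi+2\eta_n\,a\cdot\zeta+D_m^2\Psi[\xi]. \tag{4.3}$$

The next lemma is the only place where Theorems 1.1 and 1.2 differ.

**Lemma 4.1.** *Let $\gamma=\alpha$ in the case of Theorem 1.1, and $\gamma=1$ in the case of Theorem 1.2. Then for horizontal pairs near $0$,*
$$|v(y)-v(x)|\le Cth^\gamma. \tag{4.4}$$

*Proof.* Let $C_0$ be a Lipschitz constant of $v$. Fix a small $r$ and $|x_0'|\le r$, and put $\Lambda_1=C_0/r^2$. Let
$$\Phi=h^\gamma\big(k(t)+\Lambda_1|m'-x_0'|^2\big),\qquad k(t)=\Lambda^{-1}\log(1+Kt),$$
on the set $|m'-x_0'|\le r$, $h\le h_0$, $t\le t_0$, where $k(t_0)=C_0$. We choose $h_0\le r$ small, then $\Lambda$ large. Finally we take $K$ so large that $t_0\le h_0/2$ and $k'\ge\Lambda$ on $[0,t_0]$. Note that $k''=-\Lambda k'^2$ and $k(t)\ge C_0t/t_0$.

Since $v(y)-v(x)\le C_0\min\{h,2t\}$, a positive maximum of $v(y)-v(x)-\Phi$ must be interior. Take $p,q,X,Y$ from Lemma 2.3, so that $q_n-p_n=h^\gamma k'$. With $J,B$ evaluated at $x$, set
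$$\hat X=J^TXJ+B(x,q_n),\qquad\hat Y=J^TYJ+B(x,p_n).$$
Then
$$\Theta(\hat X)\ge f(x)-Ch^\gamma,\qquad\Theta(\hat Y)\le f(x). \tag{4.5}$$

Let $Q_0=\frac12h^\gamma(|k''|e_n\otimes e_n-2\Lambda_1I')$, and choose a symmetric $P$ with $Pe=D_m\Phi_h$. By (4.3) and $\Phi_{hh}\le0$, the matrices $X+Q_0$ and $Y-Q_0$ satisfy Lemma 2.1 with $L=0$. Let $M_0$ be the resulting intermediate matrix, and put
$$M=J^TM_0J+B\big(x,\tfrac12(p_n+q_n)\big),\qquad Q=J^TQ_0J+\tfrac12h^\gamma k'D^2\rho.$$
Then $\hat X\le M-Q$ and $\hat Y\ge M+Q$. By uniform convexity, for large $\Lambda$,
$$Q\ge c\Lambda h^\gamma(I+k'^2\nu\otimes\nu).$$

We claim that, with $c$ independent of $\Lambda$ and $K$,
$$\operatorname{tr}A_M+k'^2A_M[\nu]\ge c. \tag{4.6}$$
If $f(0)$ is not special, (4.5) keeps $\Theta(M)$ away from all the numbers $(n-2j)\pi/2$, $0\le j\le n$. So $M$ has a bounded eigenvalue, and (4.6) follows. If $\gamma=1$, let $\hat e=J^{-1}e$. Then $M\hat e=k'J^Te_n+O(1+\Lambda_1)$, and (4.6) follows from the identity $A_M[\hat e]+A_M[M\hat e]=|\hat e|^2$.

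Now (2.3) and (4.6) give $\Theta(\hat Y)-\Theta(\hat X)\ge\arctan(c\Lambda h^\gamma)$. This contradicts (4.5) if $h_0$ is small and $\Lambda$ is large. Hence $v(y)-v(x)\le\Phi$, and taking $x_0'=m'$ gives (4.4). $\square$

In the case of Theorem 1.2 we fix any $\alpha\in(\frac12,1)$. Thus (4.4) holds with $\gamma=\alpha$ in both cases.

**Lemma 4.2.** *Suppose (4.4) holds near $0$ for some $\gamma\in(0,1]$. Then there is $g\in C^\gamma$ such that, near $0$,*
$$|v(x',t)-tg(x')|\le Ct^{2/(2-\gamma)}. \tag{4.7}$$

*Proof.* Fix $x_0'$ and $t$, both small, and let $\lambda=v(x_0',t)/t$. On $\{|x'-x_0'|<R,\ 0<x_n<t\}$ consider
$$\bar v=(\lambda+\mu+Nt)x_n-Nx_n^2+\kappa|x'-x_0'|^2,\qquad\mu=C_1t^{\gamma/(2-\gamma)}.$$
By (2.2) and (4.2) we can fix $N$ so that $F(0,\lambda,-2Ne_n\otimes e_n)\le f(0)-\sigma/2$. Fix $\kappa$ and $R$ small. Then $\bar v$ is a strict supersolution for all small $t$ and $x_0'$.

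On the bottom $v\le\bar v$, and the same holds on the side because $|v|\le C_0t$. On the top it follows from (4.4) and Young's inequality, if $C_1$ is large. Hence $v(x_0',s)/s\le\lambda+\mu+Nt$ for $0<s\le t$. The lower bound is symmetric. So $v(x_0',s)/s$ has a limit $g(x_0')$ as $s\to0$, and (4.7) holds. By (4.4), $g\in C^\gamma$. $\square$

Fix an exponent $\theta$ with $0<\theta<2\alpha-1$.

**Lemma 4.3.** *For each $\delta>0$ there is a half ball about $0$ in which*
$$|v(x+se_n)-v(x)-g(0)s|\le\delta|s|.$$

*Proof.* We use the original coordinates. Let $p_0=\varphi_n(0)+g(0)$, and suppose
$$u(y)-u(x)-p_0s-\delta s(2-s^\theta)-Ks\,m_n,\qquad y=x+se_n,\quad0\le s\le1,$$
has a positive maximum over pairs in $\overline\Omega$. By Lemma 2.4, $y_n\le2m_n\le C/K$. So both points tend to $0$ as $K\to\infty$.

Let $t=x_n-\rho(x')$. For large $K$, Lemma 4.2 with $\gamma=\alpha$ gives
$$\tfrac12\delta s\le C(t+s)^{2/(2-\alpha)}\le CK^{-2/(2-\alpha)}.$$
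The first inequality excludes $t=0$, so the pair is interior. The second gives $K^2\le C_\delta s^{\alpha-2}$.

Apply Lemmas 2.3 and 2.1 with $P=Ke_n\otimes e_n$ and $L=\delta\theta(1+\theta)s^{\theta-1}$. We obtain $c_\delta s^{\theta+1-\alpha}\le Cs^\alpha$. This is false for large $K$, since then $s$ is small and $\theta+1-\alpha<\alpha$.

Hence $u(y)-u(x)\le s(p_0+2\delta+Ky_n)$ for some $K$. The lower bound is symmetric, and $\delta$ is arbitrary. $\square$

## 5. The sharp bound for the mixed derivatives

By (4.2) and Lemma 4.3, we can fix a half ball $B_{r_0}^+$ in which (4.4) holds and every limit $p$ of subgradients of $v$ satisfies
$$|\Theta_\nu(B(x,p_n))-f(x)|\le\frac\pi2-\frac\sigma2. \tag{5.1}$$

**Lemma 5.1.** *Let $\Phi=t\,a\cdot z+\Psi(m,h)$. Suppose $v(y)-v(x)-\Phi$ has a local maximum among horizontal pairs at a pair in $B_{r_0}^+$ with $h,t>0$. Suppose that at this pair*
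$$\Psi_{hh}\le-L_1,\qquad\Psi_h\le Nh,\qquad D_m^2\Psi\le EI-L_2e_n\otimes e_n,$$
$$|a|+|D_m\Psi_h|\le K,\qquad|D_{m'}\Psi_h|^2\le NE,$$
*where $L_1,L_2,E\ge0$, $N>0$ and $K\ge1$. Then, with $C$ independent of $\Phi$,*
$$\min\Big\{1,\frac{L_1}{K^2}\Big\}+\min\Big\{1,\frac1N,\frac{L_2}{K^2}\Big\}\le C\big(E+h^\alpha+|D_m\Phi|\big). \tag{5.2}$$

*Proof.* We may assume that $\mathcal E=E+h^\alpha+|D_m\Phi|$ is small. Take $p,q,X,Y$ from Lemma 2.3, and replace $X,Y$ by $X-EI$, $Y+EI$. This absorbs a term $2E|\xi|^2$ in (4.3).

For $\zeta=\tau e$, choose a symmetric $P_1$ with $P_1e=D_m\Psi_h+(a\cdot e)e_n$. Then
$$\mathcal D_{P_1}(\eta,\tau e)\le-L_1\tau^2.$$
For general $\zeta$ with $\zeta_n=0$, put $b=a+\Psi_{ht}e$ and $P_2=b\otimes e_n+e_n\otimes b$. Since $2\tau D_{m'}\Psi_h\cdot\xi'\le N|\zeta|^2+E|\xi|^2$,
$$\mathcal D_{P_2}(\eta,\zeta)\le2N|\zeta|^2-L_2\eta_n^2.$$

Write $\hat M=J^TMJ+B(x,p_n)$, with $J$ evaluated at $x$. By (4.1),
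$$f(x)-C\mathcal E\le\Theta(\hat X)\le\Theta(\hat Y)\le f(x)+C\mathcal E.$$
The map $J$ takes $\nu^\perp$ onto $\{\zeta_n=0\}$. So $\hat X,\hat Y,\hat P_1$ satisfy Lemma 2.1 in the direction $J^{-1}e$, with $L\ge cL_1$. Also $\hat P_2$ agrees with $B(x,p_n)$ on $\nu^\perp$. By (5.1), the matrices $\hat X,\hat Y,\hat P_2$ satisfy Lemma 2.2. The two lemmas give (5.2). $\square$

We record one consequence. Suppose $N\le Kt/h$, $L_1\ge\Lambda th^{\theta-1}$ and $L_2\ge\Lambda ht^{\theta-1}$, where $0<\Lambda\le K$ and $h\le1$. Use the first minimum when $t\ge h$ and the second when $t\le h$. Then
$$\text{the left hand side of (5.2) is at least }\ \Lambda h^\theta/K^2. \tag{5.3}$$

**Lemma 5.2.** *Near $0$, estimates (4.4) and (4.7) hold with $\gamma=1$.*

*Proof.* Choose $j>2$ with $\theta+1-\alpha<\alpha':=\alpha(1-2/j)$, and let $r=r_0/4$. On the set $|m|\le2r$, $h\le r$ take
$$\Phi=Kth(3-h^\theta-t^\theta)+\chi(m),\qquad\chi=(|m|-r)_+^j.$$
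At a positive maximum of $v(y)-v(x)-\Phi$ we have $h,t>0$ and $Kth+\chi\le Cth^\alpha$. Thus $K\le Ch^{\alpha-1}$ and $\chi\le Ch^\alpha$. For large $K$, therefore, $h$ is small and the maximum is interior. Moreover
$$|D^2\chi|+|D_m\Phi|\le Ch^{\alpha'}.$$
Apply Lemma 5.1 with $3K$ in place of $K$, $N=3Kt/h$ and $E=|D^2\chi|$. By (5.3),
$$c\,h^{\theta+1-\alpha}\le c'h^\theta/K\le Ch^{\alpha'},$$
which is false for large $K$. Hence $v(y)-v(x)\le3Kth$ when $|m|,h\le r$. Lemma 4.2 now gives (4.7) with $\gamma=1$. $\square$

## 6. Continuity of the mixed derivatives

For $r$ small, let $\mathcal K_r$ be the closure of the set of values of $D_{x'}v/x_n$ in $B_r^+$, taken at the points where $v(\cdot,x_n)$ is differentiable. By Lemma 5.2, $\mathcal K=\bigcap_r\mathcal K_r$ is a nonempty compact set.

**Lemma 6.1.** *The set $\mathcal K$ is a single point.*

*Proof.* Suppose $\mathcal K$ has diameter $\ell>0$, attained at $b_\pm$, and write $b_+-b_-=\ell e_1$ after a rotation. Replacing $u$ by $-u$ if necessary, there is a sequence $r\to0$ along which
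$$g(re_1/2)-g(-re_1/2)\le r\,(b_+\cdot e_1-\ell/2). \tag{6.1}$$
We use only these values of $r$. Put $R=2\ell$ and $a=b_+-Re_1$. Since $\mathcal K\subset\overline B_\ell(b_-)$, the set $\mathcal K$ lies in $\overline B_R(a)$ and meets its boundary only at $b_+$.

Let $v_r(x)=r^{-2}v(rx)$. For horizontal pairs in $B_1^+$,
$$v_r(y)-v_r(x)\le t\max_{b\in\mathcal K_r}b\cdot z\le t\big(a\cdot z+(R+o(1))h\big). \tag{6.2}$$
We claim that there are small $\omega,\delta>0$ such that, for small $r$,
$$v_r(y)-v_r(x)\le t(a\cdot z+R-\delta)\qquad\text{if }h=1,\ |m|\le3\omega. \tag{6.3}$$
Indeed, by (6.1) and Lemma 5.2 the left hand side is at most
$$t\big(a\cdot z+R-\ell/2+C\omega+C|z-e_1|\big).$$
This settles the case when $z$ is close to $e_1$. For the other unit vectors $z$, the quantity $\max_{\mathcal K}(b-a)\cdot z$ is uniformly less than $R$, and we use (6.2).

For $|x_0'|\le\omega$ and $0\le h\le1$ define
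$$G=t(\omega+\omega h-t)-|m'-x_0'|^2,\qquad\Xi=h\big(\exp(\Lambda G)-1\big),$$
$$\Psi=th\big(R+3\mu'-\mu'h^\theta-\mu't^\theta\big)-\mu\,\Xi,\qquad\mu'=\mu\Lambda\omega/12.$$
We will choose $\Lambda$ large, then $\mu$ small, and finally $r$ small. Where $G>0$ we have
$$t<2\omega,\qquad|m|<3\omega,\qquad|D_{m'}G|^2\le8\omega t,\qquad\Xi\le C_\Lambda th.$$

Suppose $v_r(y)-v_r(x)-t\,a\cdot z-\Psi$ has a positive maximum on $\{|m|\le3\omega,\ h\le1\}$. By (6.2), $G>0$ and $h>0$ there. By (6.3), $h<1$ if $\mu C_\Lambda\le\delta$. So the maximum is interior.

Lemma 5.1 applies to $v_r$, with right hand side $C(E+(rh)^\alpha+r|D_m\Phi|)$. For small $\mu$ we can take $K$ independent of $\Lambda$, and $N=Kt/h$. We also have $|D_m\Phi|\le Ch$.

Put $W=\mu h\exp(\Lambda G)$. Then
$$\mu\,\Xi_{hh}\ge W\Lambda^2\omega^2t^2,\qquad\mu D_m^2\Xi=W(\Lambda^2D_mG\otimes D_mG-2\Lambda I).$$
Let $0<\kappa\le\frac14$. If $t\ge\kappa\omega$, the term $-\mu\Xi$ contributes
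$$(L_1,L_2,E)=W\,(\Lambda^2\kappa^2\omega^4,\ 0,\ 2\Lambda).$$
If $t\le\kappa\omega$, then $G_t\ge\omega/2$, so $(D_mG\cdot\eta)^2\ge\frac18\omega^2\eta_n^2-8\kappa\omega^2|\eta|^2$. The contribution is then
$$(L_1,L_2,E)=W\,\big(0,\ \tfrac18\Lambda^2\omega^2,\ 2\Lambda+8\kappa\omega^2\Lambda^2\big).$$
Choose $\kappa$ small and then $\Lambda$ large, so that $L_1+L_2\ge2CK^2E$ in both cases, with $C$ as in (5.2). For small $\mu$ we also have
$$L_1+L_2\le h/K\le\min\{1,1/N\},\qquad|D_{m'}\Psi_h|^2\le C_\Lambda\mu^2t\le NE.$$
With these values of $L_1,L_2$, the left hand side of (5.2) is at least $2CE$.

The terms containing $\mu'$ also contribute to $L_1$ and $L_2$, and add nothing to $E$. By (5.3), their contribution alone makes the left hand side at least $c\mu'h^\theta$. Averaging the two lower bounds, we get
$$CE+\tfrac12c\mu'h^\theta\le CE+C'(rh)^\alpha.$$
Since $\theta<\alpha$, this is false for small $r$.

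Thus $v_r(y)-v_r(x)\le t\,a\cdot z+\Psi$. Take $x_0'=m'$ and $t\le\omega/2$. Then $\mu\Xi\ge6\mu'th$, so $\Psi\le(R-3\mu')th$. It follows that $\mathcal K\subset\overline B_{R-3\mu'}(a)$, contradicting $b_+\in\mathcal K$. $\square$

## 7. The perturbation argument

We use two known results.

**(A)** (Savin [17]; Fan [9, Theorem 1.7] for Hölder right hand sides.) Let $\mathcal F$ be a smooth elliptic operator, uniformly elliptic near $0$, with $\mathcal F(0)=0$. There are $\delta,C>0$ such that every viscosity solution of $\mathcal F(D^2w)=f$ in $B_1$ with $\|w\|_{L^\infty}+\|f\|_{C^\alpha}\le\delta$ satisfies $\|w\|_{C^{2,\alpha}(B_{1/2})}\le C$.

**(B)** (Silvestre and Sirakov [18, Theorems 1.2 and 1.3].) Let $\mathcal F$ be $C^1$ and uniformly elliptic, and let $f\in C^\alpha$. A viscosity solution of $\mathcal F(D^2w)=f$ with $C^{2,\alpha}$ values on a $C^{2,\alpha}$ boundary portion is $C^{2,\alpha_1}$ near that portion, for some $\alpha_1>0$.

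*Proof of Theorems 1.1 and 1.2.* Let $\mathcal K=\{b\}$. By (4.2) and (2.2) there is a unique $c_0$ such that
$$M_0=B(0,g(0))+b\otimes e_n+e_n\otimes b+c_0e_n\otimes e_n$$
satisfies $\Theta(M_0)=f(0)$. We show that $u$ is $C^2$ at interior points near $0$, and that $D^2u\to M_0$ at $0$.

Let $(x_k',t_k)\to0$ with $t_k>0$, and set
$$v_k(y)=t_k^{-2}\big[v(x_k'+t_ky',t_ky_n)-g(x_k')t_ky_n\big].$$
By Lemmas 5.2 and 6.1, $|v_k(0,y_n)|\le Cy_n^2$, and
$$v_k(y)-v_k(0,y_n)-y_n\,b\cdot y'\to0\qquad\text{locally uniformly}.$$
Put $Q_k=y_n\,b\cdot y'+\frac12c_0y_n^2+\lambda_ky_n$, where the bounded numbers $\lambda_k$ are chosen so that $Q_k(0,2)=v_k(0,2)$. On any bounded part of the slab $0\le y_n\le2$, we have $|v_k-Q_k|\le C+o(1)$, with $C$ independent of that part. On the two faces, $v_k-Q_k\to0$ locally uniformly.

Fix $\kappa>0$ with $\kappa\operatorname{tr}A_{M_0}<A_{M_0}[e_n]$. For small $\delta$ and large $k$, the functions
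$$Q_k\pm\delta\big(1+y_n(2-y_n)+\kappa|y'|^2\big)$$
are a strict supersolution and a strict subsolution of the rescaled equation (4.1) in the cylinder $|y'|^2\le2C/(\delta\kappa)$. They enclose $v_k$ on its boundary. Hence $v_k-Q_k\to0$ locally uniformly in the slab.

In the original coordinates, consider the ball of radius $t_k/2$ about the point corresponding to $(x_k',t_k)$. On this ball $u$ differs by $o(t_k^2)$ from a quadratic polynomial with Hessian $M_0$. Rescale the difference, and apply (A) to $\mathcal F(M)=\Theta(M_0+M)-\Theta(M_0)$. By interpolation the rescaled difference tends to zero in $C^2$ near the centre. This proves the assertion.

So $u$ is a classical solution with bounded Hessian near $x_0$. After modifying $\arctan$ outside a large interval, the equation is uniformly elliptic. By (B), $u\in C^{2,\alpha_1}$ up to the boundary near $x_0$.

Linearizing at a point $x_1$ now gives an equation with constant coefficients whose right hand side is Hölder continuous at $x_1$ with exponent $\min\{\alpha,2\alpha_1\}$. The pointwise Schauder estimates give $u\in C^{2,\min\{\alpha,2\alpha_1\}}$. After finitely many repetitions, $u\in C^{2,\alpha}$. $\square$

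## 8. Examples

*Proof of Theorem 1.3.* (i) Let $s=\sqrt{1-|x|^2}$ and $u=s^3-\frac12as^2$, with $a\in\mathbb R$. The eigenvalues of $D^2u$ are $a+3/s-6s$ and, with multiplicity $n-1$, $a-3s$. The phase is a smooth function of $s\in[0,1]$, so it belongs to $C^{1/2}(\overline B_1)$. Its boundary value is $\frac\pi2+(n-1)\arctan a$. The functions $\pm u$ realize every non-special value, and their Hessians blow up on $\partial B_1$.

(ii) In the unit disc let $\xi=x_2$, $\eta=\frac12(1-|x|^2)$ and $r^2=\xi^2+\eta^2$. Set
$$u=W(\xi,\eta)=\xi\eta\,r^{-\alpha}.$$
Then $u$ vanishes on the circle and is smooth in the closed disc except at $(\pm1,0)$. Near these two points $(\xi,\eta)$ are smooth coordinates. In the associated polar coordinates $(r,\vartheta)$,
$$\det D^2W=-(1-\alpha)\,r^{-2\alpha}\Big[\tfrac14(4-\alpha^2)\sin^22\vartheta+(1-\alpha)\cos^22\vartheta\Big].$$
Hence $\det D^2u\le-cr^{-2\alpha}$ for small $r$, and there
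$$\psi=\arctan\frac{\Delta u}{1-\det D^2u},\qquad|\psi|\le Cr^\alpha,\qquad|D\psi|\le Cr^{\alpha-1}.$$
So $\psi\in C^\alpha(\overline B_1)$ and $\psi(\pm1,0)=0$.

On the circle we have $W_{\xi\xi}=W_{\eta\eta}=0$, $W_\eta=\xi|\xi|^{-\alpha}$ and $W_{\xi\eta}=(1-\alpha)|\xi|^{-\alpha}$. Therefore
$$\tan\psi=\frac{-2(2-\alpha)\,\xi|\xi|^\alpha}{(1-\alpha)^2+|\xi|^{2\alpha}-(2-\alpha)^2\xi^2}$$
near $\xi=0$, and the trace of $\psi$ is $C^1$. The mixed derivative $W_{\xi\eta}$ is unbounded. $\square$

## References

[1] A. Bhattacharya, The Dirichlet problem for Lagrangian mean curvature equation, arXiv:2005.14420.

[2] G. Barles, A weak Bernstein method for fully nonlinear elliptic equations, Differential Integral Equations 4 (1991), 241–262.

[3] A. Bhattacharya and W. J. Ogden, Nonuniqueness of solutions to the Lagrangian mean curvature equation, arXiv:2608.22114.

[4] L. Caffarelli, L. Nirenberg and J. Spruck, The Dirichlet problem for nonlinear second order elliptic equations III, Acta Math. 155 (1985), 261–301.

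[5] M. Cirant and K. R. Payne, Comparison principles for viscosity solutions of elliptic branches of fully nonlinear equations independent of the gradient, Math. Eng. 3 (2021).

[6] T. C. Collins, S. Picard and X. Wu, Concavity of the Lagrangian phase operator and applications, Calc. Var. Partial Differential Equations 56 (2017).

[7] M. G. Crandall, H. Ishii and P.-L. Lions, User's guide to viscosity solutions of second order partial differential equations, Bull. Amer. Math. Soc. 27 (1992), 1–67.

[8] Q. Ding, Hessian estimates for Lagrangian mean curvature equation with Lipschitz critical and supercritical phases, arXiv:2411.07511.

[9] Z. Fan, A generalization of Savin's small perturbation theorem for fully nonlinear elliptic equations and applications, arXiv:2509.01138.

[10] F. R. Harvey and H. B. Lawson, Dirichlet duality and the nonlinear Dirichlet problem, Comm. Pure Appl. Math. 62 (2009), 396–443.

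[11] H. Ishii and P.-L. Lions, Viscosity solutions of fully nonlinear second-order elliptic partial differential equations, J. Differential Equations 83 (1990), 26–78.

[12] N. V. Krylov, Boundedly inhomogeneous elliptic and parabolic equations in a domain, Izv. Akad. Nauk SSSR Ser. Mat. 47 (1983), 75–108.

[13] C. Li and W. Wei, Sharp small-height estimates for subcritical special Lagrangian equations in dimension three, arXiv:2610.01986.

[14] S. Lu, On the Dirichlet problem for Lagrangian phase equation with critical and supercritical phase, arXiv:2204.05420.

[15] C. Mooney and O. Savin, Non $C^1$ solutions to the special Lagrangian equation, Duke Math. J. 173 (2024).

[16] N. Nadirashvili and S. Vlăduţ, Singular solution to special Lagrangian equations, Ann. Inst. H. Poincaré Anal. Non Linéaire 27 (2010), 1179–1188.

[17] O. Savin, Small perturbation solutions for elliptic equations, Comm. Partial Differential Equations 32 (2007), 557–578.

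[18] L. Silvestre and B. Sirakov, Boundary regularity for viscosity solutions of fully nonlinear elliptic equations, Comm. Partial Differential Equations 39 (2014), 1694–1717.

[19] N. S. Trudinger, On the Dirichlet problem for Hessian equations, Acta Math. 175 (1995), 151–164.

[20] N. S. Trudinger and X.-J. Wang, Boundary regularity for the Monge–Ampère and affine maximal surface equations, Ann. of Math. 167 (2008), 993–1028.

[21] D. Wang and Y. Yuan, Singular solutions to special Lagrangian equations with subcritical phases and minimal surface systems, Amer. J. Math. 135 (2013), 1157–1177.

[22] X.-J. Wang, Regularity for Monge–Ampère equation near the boundary, Analysis 16 (1996), 101–107.

[23] X. Zhou, Hessian estimates for Lagrangian mean curvature equation with sharp Lipschitz phase, arXiv:2311.13867.
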